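\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\relint}{relint}

\title{Unimodular triangulations of lattice polytopes with long edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
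A lattice polytope whose edges are long compared to its dimension is known to be integrally closed. We prove that it has a unimodular triangulation: for each $d$ there is a number $\ell_d$ such that every $d$-dimensional lattice polytope with all edges of lattice length at least $\ell_d$ admits one. There is no hypothesis on the volume or the normal fan, and the polytope need not be a dilate. The main tool is the resolution of a product by totally ordered chains, which underlies the ordered product of manifolds with fibered corners. We combine it with the flatness theorem to triangulate dilates by powers of a prescribed integer, uniformly, and then patch triangulations belonging to coprime dilation factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

A triangulation of a lattice polytope $P\subset\bbR^d$ is \emph{unimodular} if its maximal simplices are lattice simplices of volume $1/d!$. Such triangulations correspond to crepant resolutions of Gorenstein toric singularities, and they are the combinatorial ingredient of semistable reduction. They need not exist when $d\geq3$. On the other hand, Knudsen, Mumford and Waterman \cite{KKMS} proved that some dilate $cP$ always has one, which suggests that the only obstruction is a lack of room. The problem is to say how much room is enough.

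Two kinds of answer are in the literature. Results of the first kind produce triangulations, with a dilation factor that depends on $P$. Haase, Paffenholz, Piechnik and Santos \cite{HPPS} bound $c$ by a doubly exponential function of the volume, and Liu \cite{Liu} shows that every $c$ beyond a threshold depending on $P$ will do. In dimension 3 one can take $c=4$ by Kantor and Sarkaria \cite{KS}, or any $c\geq6$ by Santos and Ziegler \cite{SZ}. In higher dimensions the existence of even one factor depending only on $d$ is posed as a problem in \cite{SZ,Liu}.

Results of the second kind depend only on $d$, and have weaker conclusions. Bruns and Gubeladze \cite{BG} cover all large dilates by unimodular simplices. Gubeladze \cite{Gub} dispenses with dilation and measures room by the lattice lengths of the edges: if these are at least $4d(d+1)$, then $P$ is integrally closed, meaning that each lattice point of $kP$ is a sum of $k$ lattice points of $P$. Haase and Hofmann \cite{HH} lowered the bound to $2d(d+1)$.

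We obtain the conclusion of the first kind under the weakest hypothesis of the second.

\begin{thm*}[Theorem~\ref{T:main}]
For every $d$ there is an integer $\ell_d$ such that every $d$-dimensional lattice polytope whose edges all have lattice length at least $\ell_d$ has a unimodular triangulation.
\end{thm*}

A polytope with long edges can be very far from a dilate. It can be a simplex whose edge lengths have no common factor, and it can have arbitrarily many vertices. We show that it is nevertheless \emph{locally} a dilate, by one of $d+1$ pairwise coprime factors that may be prescribed in advance. To use this we need uniform dilation factors that are coprime to one another, and most of the paper is spent on the following step.

\begin{thm*}[Theorem~\ref{T:dilate}]
For every $d$ and every $n\geq 2d+2$ there is a power $c$ of $n$ such that $cK$ has a unimodular triangulation for every lattice simplicial complex $K$ in $\bbR^d$.
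\end{thm*}

\noindent We comment on the statements.
\begin{itemize}
\item In toric terms, let $X$ be an affine Gorenstein toric variety of dimension $d+1$ with a fixed point. If $X$ has a transverse $A_m$ singularity with $m\geq\ell_d$ along each orbit of codimension 2, then it has a proper crepant resolution.
\item The main theorem applies in particular to $cP$ for all $P$ and all $c\geq\ell_d$. An example in \cite{SZ} shows that $\ell_d\geq d/2$.
\item We do not claim that the triangulations are regular, that is, that the resolutions are projective. The proof is effective, but we have not estimated $\ell_d$.
\end{itemize}

\medskip
Our starting point is the ordered product of Kottke and Rochon \cite{KR}. Once the boundary faces of two manifolds with corners are ordered, they resolve the corners of the product by totally ordered chains, and the resolution is compatible with faces and projections. For two simplices this is the classical staircase triangulation. Its cells are joins of faces of \emph{different} copies of one factor, so it interpolates between unrelated triangulations of those copies. We use this to patch triangulations (\S\ref{S:ordprod}). In a fiber of the projection each cell is the product of an initial and a final face, and either of these can absorb a change in the size of the fiber. By letting the choice in each factor of a join be dictated by the preceding factor, cyclically and with one twist, we make room for the flatness theorem (\S\ref{S:split}). Finally, in analogy with the resolution of a stratified space to a manifold with fibered corners, we thicken the faces of a complex to products and treat them in order of depth. This removes unwanted denominators (\S\ref{S:separation}).

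Other ideas have the following sources. For a join of two segments, the cyclic arrangement is in essence the way two lattice paths are made to cross in \cite{KS}, and cyclic rules of a similar kind occur in the cube tilings of \cite{LS}. Box points, concentric copies of a simplex and Cayley polytopes are used as in \cite{KKMS,HPPS,ALT,Liu}, and coprime dilation factors appear in \cite{Liu}. The view of a circuit as a cobordism between its upper and lower boundary in \S\ref{S:simplices} is that of \cite{Mor}.

\smallskip
The paper is arranged as follows. Notation and the properties of ordered products are collected in \S\ref{S:bkg}. In \S\ref{S:thin} we define thin polyhedra and cut a special class of simplices into thin pieces. This is extended to arbitrary complexes in \S\ref{S:marked}, which ends with Theorem~\ref{T:dilate}. The main theorem is deduced in \S\ref{S:long}. Appendix~\ref{S:volume} contains a form of the Knudsen--Mumford--Waterman argument that is independent of the number of simplices.

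\section{Background}\label{S:bkg}

\subsection{Subdivisions}\label{S:subdiv}
A \emph{complex} is a finite polyhedral complex in a real vector space. A subdivision or triangulation of a complex is required to subdivide each of its cells. The \emph{carrier} of a set is the smallest cell containing it, and $*$ denotes the join. For a polyhedron $E$ we write $\dir E$ for the linear space parallel to $\aff E$, and $E^\xi$ for the face on which a linear functional $\xi$ is minimal. The same notation is used for finite sets. The \emph{width} of $\xi$ on $E$ is $\sup_E\xi-\inf_E\xi$.

The \emph{volume} $\vol\sigma$ of a lattice simplex $\sigma$ is the index in $\bbZ^d\cap\dir\sigma$ of the lattice generated by its edges. It does not increase on passing to a face, and $\sigma$ is unimodular when it equals 1. A lattice polytope is \emph{$c$-divisible} if its vertices are congruent modulo $c\bbZ^d$.

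We use three standard operations \cite{DRS}.
\begin{itemize}
\item \emph{Pulling} triangulates a complex of polytopes without new vertices.
\item \emph{Coning} extends a triangulation of a subcomplex: the remaining cells are coned from relatively interior points, in order of increasing dimension.
\item A function $\omega$ on a finite set $Y$ defines a \emph{regular subdivision}, whose cells are the convex hulls of the sets on which $\omega+\xi$ is minimal, for $\xi$ linear. Applying a second function to each of these sets gives a finer subdivision.
\end{itemize}
If $\omega$ is $-1$ on a nonempty subset $Y'\subset Y$ and $0$ elsewhere, then each maximal cell other than $\conv Y'$ has the form
\begin{equation}\label{E:shell}
\conv\big(Y^\xi\cup Y'^\xi\big),\qquad\text{where }\min_Y\xi<\min_{Y'}\xi .
\end{equation}

We also use Khinchine's flatness theorem \cite{KL}: a convex body in $\bbR^m$, $m\geq1$, with no lattice point in its interior has width at most $f(m)$ for some nonzero integer functional, where $f(m)$ depends only on $m$.

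\subsection{Ordered products}\label{S:ordprod}
Let $G$ be a simplex with ordered vertices $v_0,\dots,v_e$, and let $G^{[p,q]}$ be the face spanned by $v_p,\dots,v_q$. The product of two ordered simplices is triangulated by the totally ordered chains of pairs of vertices. The cones of this triangulation at the first or last vertex form the refinement that defines the ordered product of two interior minimal or two interior maximal spaces in \cite{KR}.

Suppose that $G$ is a lattice simplex. A \emph{copy} of $G$ is a lattice translate of $aG$ for a positive integer $a$. A lattice triangulation of a copy is \emph{admissible} if, for each face $G'$, the simplices in the copy of $G'$ have volume at most $\vol G'$. An example is the \emph{canonical} triangulation \cite{KKMS,HPPS}: write the points of $aG$ as $\sum x_iv_i$ with $\sum x_i=a$, and cut along all hyperplanes $x_p+\dots+x_q\in\bbZ$. It restricts to the canonical triangulation of each face.

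Let $E_0,\dots,E_s$ be copies of $G$ whose first vertices $p_0,\dots,p_s$ are affinely independent modulo $\dir G$. Their convex hull $E$ is projectively equivalent to the product of $G$ and an $s$-simplex. The chains therefore triangulate $E$ into the joins
\begin{equation}\label{E:chains}
E_0^{[i_0,i_1]}*E_1^{[i_1,i_2]}*\dots*E_s^{[i_s,i_{s+1}]},\qquad 0=i_0\leq i_1\leq\dots\leq i_{s+1}=e .
\end{equation}
Let $\nu(E)$ be the index in $\bbZ^d\cap\dir E$ of the lattice generated by the edges of $G$ and the vectors $p_l-p_0$.

\begin{lem}\label{L:product}
Any admissible triangulations of $E_0,\dots,E_s$ extend to a lattice triangulation of $E$ with volumes at most $\nu(E)$. The construction commutes with restriction to faces.
\end{lem}
\begin{proof}
Subdivide each simplex \eqref{E:chains} by joining the triangulations of its factors. The spaces $\dir G^{[i_l,i_{l+1}]}$ are complementary in $\dir G$, and the edges of these faces generate the edge lattice of $G$. A block triangular determinant then shows that a maximal simplex $\delta_0*\dots*\delta_s$ has volume
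$\nu(E)\prod_l\big(\vol\delta_l/\vol G^{[i_l,i_{l+1}]}\big)\leq\nu(E)$.
\end{proof}

Now let $\sigma$ be a lattice simplex with vertices $v_i$ and opposite facets $G_i$. Let $b=\sum b_iv_i$ be a lattice point with $b_i\geq0$, such that $h=\sum b_i$ is an integer with $0<h<a$. The copy $\sigma'=b+(a-h)\sigma$ is the image of $a\sigma$ under a homothety centered at $ab/h\in a\sigma$. Hence $a\sigma$ is subdivided into $\sigma'$ and the \emph{collar cells}
\begin{equation}\label{E:collar}
\conv\big(aG_i\cup(b+(a-h)G_i)\big),\quad b_i>0,\qquad\text{for which }\nu=b_i\vol\sigma .
\end{equation}

\begin{cor}\label{C:excision}
Let $T'$ be a subcomplex of a lattice simplicial complex $T$ in $\bbR^d$. Suppose that each simplex of $T$ not in $T'$ is a translate of $a\sigma$, for some unimodular $\sigma$ and some integer $a\geq d+2$. Then every unimodular triangulation of $T'$ extends to one of $T$.
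\end{cor}
\begin{proof}
Extend over the simplices in order of dimension. Use \eqref{E:collar} with all $b_i=1$, give $\sigma'$ its canonical triangulation, and apply Lemma~\ref{L:product} to the collar cells.
\end{proof}

\section{Thin subdivisions}\label{S:thin}

In this section and the next we fix $d$ and an integer $n\geq2d+2$, and put $R=\bbZ[1/n]$. An \emph{$R$-point} is a point with coordinates in $R$. A quantity is \emph{bounded} if it is bounded in terms of $d$, $n$ and the bounds assumed in the statement at hand. The number of cells of a complex never enters a bound.

We work in $\bbR^{d+1}$ and call the last coordinate the \emph{height}. Polytopes in $\bbR^d$ are placed at height 1, and linear subspaces of $\bbR^d$ at height 0. A set of points is \emph{controlled} if their heights are bounded and their coordinates have a bounded common denominator. A polyhedron is controlled if its vertices are, and its recession cone is generated by controlled points. Such a polyhedron has a controlled relatively interior point, which is an $R$-point if the data are. To get one, choose an affine basis among the vertices and the sums of a vertex and a generator, and combine it with positive coefficients in $\frac1n\bbZ$. We always cone from such points.

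Polyhedra may be unbounded but contain no lines. We view them projectively, as polytopes with a face at infinity, and faces at infinity are never subdivided. A \emph{cylinder} is a polyhedron $\lambda+C$, where $\lambda$ is a simplex, $C$ is a cone and $\dir\lambda\cap\spn C=0$. Projectively it is the join of $\lambda$ with a face at infinity, so coning produces cylinders.

\begin{defn}
Let $V\subset\bbR^d$ be a nonzero rational subspace. A polyhedron $E$ is \emph{parallel} to $V$ if $V\subset\dir E$. It is \emph{$V$-thin}, or \emph{thin}, if there is a real linear functional $\psi$ of bounded width on $E$ that is nonzero on $V$ and integral on $V\cap\bbZ^d$.
\end{defn}

\begin{lem}\label{L:thin}\mbox{}
\begin{enumerate}
\item A subset of a thin polyhedron is thin, and so is a rational polyhedron not parallel to $V$.
\item Let $U\supset V$ be a subspace, and let $E_0,\dots,E_s$ be polyhedra that project to affinely independent points modulo $U$. If a single functional shows that all $E_k$ are thin, then their convex hull is thin.
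\item Suppose that $E$ is thin and that $V$ is the common kernel of integer functionals of bounded width on $E$. Then some integer functional of bounded width on $E$ is nonzero on $V$.
\end{enumerate}
\end{lem}
\begin{proof}
In the second case of (a), there is an integer functional that vanishes on $\dir E$ and not on $V$. For (b), add to $\psi$ a functional vanishing on $U$, chosen so that the minima on the $E_k$ become equal. For (c), extend $\psi|_V$ to an integer functional $\psi_0$. Then $\psi-\psi_0=\sum a_i\phi_i$ for a linearly independent set of the given functionals $\phi_i$, and we take $\psi_0+\sum\lfloor a_i\rfloor\phi_i$.
\end{proof}

By (c), subdividing into thin pieces gains one integer functional of bounded width. After $d$ such steps the pieces will have bounded volume.

\subsection{Blocks}\label{S:blocks}
Let $C$ be a controlled cone, possibly $\{0\}$, and put $V^+=V+\spn C$.

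\begin{defn}\label{D:block}
A \emph{block} is a complex consisting of polyhedra
\[
E_I=\conv\Big(Q\cup\bigcup_{k\in I}F_k\Big)
\]
and their faces, where $I$ runs over a family of index sets closed under taking subsets. The polyhedra $Q$ and $F_k$ are controlled, have recession cone $C$, and satisfy the following.
\begin{enumerate}
\item $\dir Q=V^+$, and for each $I$ the polyhedra $Q$ and $F_k$, $k\in I$, project to affinely independent points modulo $V^+$.
\item $Q=Q_0+\ve F$, where $F$ is a translate of $C+\sum_kF_k$ and $\dir F\neq V^+$. Here $Q_0$ and $F$ are controlled with recession cone $C$, and $\ve\in(0,1]$ has bounded denominator.
\end{enumerate}
The \emph{interior} of the block is $\bigcup_I\relint E_I$. Its complement in the block is the union of the faces not containing $Q$.
\end{defn}

\begin{lem}\label{L:block}
A block has a controlled subdivision, leaving unchanged the faces that do not contain $Q$, in which every recession cone is a face of $C$ and every cell with recession cone $C$ is thin. If the data are defined over $R$, then so is the subdivision.
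\end{lem}
\begin{proof}
We use induction on the dimension of $W=\dir F$. A bar denotes the image modulo $W$. Put $\ve'=\ve/n$ and $Q_1=Q_0+(\ve-\ve')F$, so that $Q=Q_1+\ve'F$. Since $C\subset W\neq V^+$, the image $\bar Q_1$ is a polytope of positive dimension. Let $\Gamma=\frac1c\bbZ^{d+1}$, where $c$ is the least common denominator of the vertices of $Q_0$ and $\ve'F$ and the generators of $C$.

Each $y\in\bar\Gamma\cap\relint\bar Q_1$ has a controlled lift in $\frac1n\Gamma\cap\relint Q_1$. Indeed, choose $x_0$ in the convex hull of the vertices of $Q_0$ so that $x_0+(\ve-\ve')F$ lies over $y$. Choose an affine basis $f_0,\dots,f_m\in\Gamma$ of $(\ve-\ve')F$ with bounded heights, where $m\leq d$. The points
\[
x_0+f_0+\sum_i\theta_i(f_i-f_0),\qquad 0<\theta_i\leq1/n,
\]
are relatively interior to the fiber of $Q_1$ over $y$, hence to $Q_1$. The affine hull of this fiber meets $\Gamma$, so one of them lies in $\frac1n\Gamma$.

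Choose one such lift for each $y$. Let $g$ be a strictly convex negative function on $\bar Q_1$. Give each lift $x$ the weight $\omega(x)=g(\bar x)$, and give the vertices of $Q_1$ weight 0. For a functional $\xi\geq0$ on $C$, let $Q_{1,\xi}$ be the sum of $C^\xi$ and the convex hull of the points minimizing $\omega+\xi$, and put $Q_\xi=Q_{1,\xi}+\ve'F^\xi$. The polyhedra
\begin{equation}\label{E:child}
\conv\Big(Q_\xi\cup\bigcup_{k\in I}F_k^\xi\Big)
\end{equation}
and their faces subdivide $E_I$. Indeed, they are the cells of the regular subdivision in which $x+\ve'f$ has weight $\omega(x)$, for $f$ a vertex of $F$, while the vertices of the $F_k$ and the directions of $C$ have weight 0. Here Definition~\ref{D:block}(a) lets us equalize the minima on $Q$ and the $F_k$ without changing $\xi|_{V^+}$. All points of negative weight lie in $\relint Q$, so the faces not containing $Q$ are unchanged.

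Consider a maximal cell \eqref{E:child} with recession cone $C$, so that $\xi$ vanishes on $C$. Since $\dir F_k^\xi\subset\dir F^\xi\subset\dir Q_\xi$, we have $\dir Q_\xi=V^+$.

If $\xi|_W\neq0$, then $Q_\xi$ and the $F_k^\xi$ form a block with $\dim F^\xi<\dim F$, which we subdivide by induction. This affects only faces containing $Q_\xi$, so the subdivisions of these blocks fit together.

If $\xi|_W=0$, we claim that no $y\in\bar\Gamma$ is relatively interior to $\bar Q_{1,\xi}$. Otherwise write $y$ as a nontrivial convex combination of images of minimizers. As $\omega(x)\geq g(\bar x)$ for all weighted points and $g$ is strictly convex, $\omega+\xi$ would be smaller at the lift of $y$ than its minimum. The flatness theorem now gives a nonzero functional on $V^+$ that vanishes on $W$, is integral on $\Gamma\cap V^+$, and has bounded width on $Q_\xi$. It is constant on each $F_k$, and it is nonzero on $V$ because $V+W=V^+$. The cell is thin by Lemma~\ref{L:thin}(b).

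Any other cell with recession cone $C$ is a face of one of those just treated.
\end{proof}

We apply the lemma by \emph{substitution}. Suppose that $\cC$ is a controlled complex of cylinders, that every face of a block is a union of cells of $\cC$, and that the interior of the block is open in $|\cC|$. Remove the cells of $\cC$ that meet the interior, insert the cells of Lemma~\ref{L:block} that meet it, and cone the inserted cells. The result is a controlled complex of cylinders with the same support. Each of its cells that lies in the block and has recession cone $C$ is thin. Blocks with disjoint interiors can be substituted simultaneously.

\subsection{Split simplices}\label{S:split}
Let $\sigma$ be a simplex and $0\neq V\subset\dir\sigma$. The smallest face of $\sigma$ parallel to $V$ is its \emph{core}. It is spanned by the vertices whose barycentric coordinates are not constant along $V$. We call $\sigma$ \emph{split} if $V$ is spanned by edges of $\sigma$. In that case the core is
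\begin{equation}\label{E:split}
\tau=S_0*\dots*S_r,\qquad V=\bigoplus_k\dir S_k,\qquad a_k=\dim S_k\geq1 .
\end{equation}

\begin{prop}\label{P:cyclic}
A controlled simplex \eqref{E:split} is covered by blocks with $C=\{0\}$ whose interiors are disjoint and open in $\aff\tau$. All faces of these blocks are subcomplexes of one triangulation of $\tau$. In barycentric coordinates, the blocks and the triangulation are defined over $R$ and depend only on $n$ and $a_0,\dots,a_r$.
\end{prop}
\begin{proof}
If $r=0$, take $Q=\tau$ and no $F_k$. Suppose that $r\geq1$, and order the vertices of each $S_k$ from $0$ to $a_k$. Let $y_{k,i}$ be the sum of the barycentric coordinates of the vertices of $S_k$ with index less than $i$, so that
\[
0=y_{k,0}\leq y_{k,1}\leq\dots\leq y_{k,a_k+1}=:t_k .
\]
The map $t=(t_0,\dots,t_r)$ is the projection along $V$, with fibers $\sum t_kS_k$. Fix positive $\alpha_k,\beta_k\in R$ such that the numbers $\gamma_k=\alpha_k+\beta_k$ have sum 1, and put
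\[
m=\min_k t_k/\gamma_k,\qquad s_k=t_k-m\gamma_k,\qquad \theta_k^-=m\alpha_k,\qquad\theta_k^+=m\alpha_k+s_k .
\]
These functions are affine on each of the polytopes $\tau_l=\{s_l=0\}$, which subdivide $\tau$.

To a multi-index $i=(i_0,\dots,i_r)$ with $0\leq i_k\leq a_k$ we attach signs $\epsilon_k\in\{+,-\}$ by the rule
\begin{equation}\label{E:rule}
\epsilon_k=+\iff i_{k-1}>0\quad(k\geq1),\qquad\qquad\epsilon_0=+\iff i_r=0 .
\end{equation}
Let $B_i\subset\tau$ be defined by
\begin{equation}\label{E:Bi}
y_{k,i_k}\leq\theta_k^{\epsilon_k}\leq y_{k,i_k+1}\qquad(0\leq k\leq r).
\end{equation}
The $B_i$ cover $\tau$. Indeed, on $\tau_l$ we have $\theta_l^+=\theta_l^-$, so $i_l$ can be chosen without knowing $\epsilon_l$. This determines $\epsilon_{l+1}$, then $i_{l+1}$ can be chosen, and so on cyclically. The same argument shows that the open subsets of $\relint\tau$ on which \eqref{E:Bi} holds strictly are disjoint.

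The inequalities $y_{k,p}\leq\theta\leq y_{k,p+1}$ cut out the cell $\theta S_k^{[0,p]}+(t_k-\theta)S_k^{[p,a_k]}$ of $t_kS_k$, which is a fiber of \eqref{E:chains}. Hence the fiber of $B_i$ over $t$ is $mQ+\sum s_kF_k$, where
\[
Q=\sum_k\big(\alpha_kS_k^{[0,i_k]}+\beta_kS_k^{[i_k,a_k]}\big),\qquad
F_k=\begin{cases}S_k^{[0,i_k]}&\text{if }\epsilon_k=+,\\ S_k^{[i_k,a_k]}&\text{if }\epsilon_k=-.\end{cases}
\]
So $B_i$ is the union of the polytopes $E_I$ for $I\subsetneq\{0,\dots,r\}$, and the union of their relative interiors is the open set just described. For $F=\sum F_k$ and $\ve=\min_k\min(\alpha_k,\beta_k)$, the polytope $\ve F$ is a Minkowski summand of $Q$. If $\dir F=V$, then $F_k=S_k$ for all $k$, so $\epsilon_k=+$ exactly when $i_k>0$. This contradicts \eqref{E:rule}. Thus $B_i$ is a block.

Finally, cut each $\tau_l$ along all hyperplanes $y_{k,p}=\theta_k^\pm$. Since $0\leq\theta_k^-\leq\theta_k^+\leq t_k$ throughout $\tau_l$, a vertex of this subdivision lies over a vertex of $t(\tau_l)$ and has each $y_{k,p}$ in $\{0,\theta_k^-,\theta_k^+,t_k\}$. Its barycentric coordinates are therefore in $R$. Pulling gives the triangulation.
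\end{proof}

\begin{cor}\label{C:split}
A split simplex whose vertices are controlled $R$-points has a triangulation into thin simplices whose vertices are controlled $R$-points.
\end{cor}
\begin{proof}
Substitute the blocks of Proposition~\ref{P:cyclic} into the triangulation of the core $\tau$. Join the result with the opposite face and use Lemma~\ref{L:thin}(b) with $U=\dir\tau$.
\end{proof}

\section{Marked complexes}\label{S:marked}

Thin triangulations of adjacent cells need not agree, and the vertices of a common refinement need not be $R$-points. We avoid common refinements by moving the cells apart.

\begin{defn}\label{D:marked}
A \emph{marked complex} is a complex $K$ of polytopes in $\bbR^d$ whose vertices are controlled $R$-points, with a set of \emph{active} cells and a nonzero subspace $V_D\subset\dir D$ for each active $D$, such that:
\begin{enumerate}
\item $V_D$ is the common kernel of a set of integer functionals of bounded width on $D$;
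\item a face $D'$ of a cell $D$ is active if and only if $D$ is active and $V_D\subset\dir D'$, and then $V_{D'}=V_D$.
\end{enumerate}
Inclusion generates an equivalence relation on active cells. The subcomplexes generated by its classes are the \emph{components} of $K$. A triangulation of $K$ is \emph{thin} if its vertices are controlled $R$-points and each simplex contained in an active cell $D$ is $V_D$-thin.
\end{defn}

\subsection{Separation}\label{S:separation}

\begin{prop}\label{P:separation}
If all components of a marked complex $K$ have thin triangulations, with common bounds, then so does $K$.
\end{prop}

The given triangulations need not agree where components meet.

\begin{proof}
For a cell $\rho$ of $K$, placed at height 1, let $\wh\rho$ be the cone it generates, and put $\wh\emptyset=\{0\}$. Let $N$ be the part of $\bigcup\wh\rho$ of height at least 1. We subdivide $N$ and then take a horizontal slice.

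\emph{Step 1: thickening the faces.} Choose a controlled point $x_D\in\relint D$ for each cell $D$. The part of $\wh D$ in $N$ is projectively a prism over $D$. Coning these prisms from the points $x_D$, in order of dimension, subdivides $N$ into the cylinders
\begin{equation}\label{E:initial}
\conv(x_{D_0},\dots,x_{D_s})+\wh\rho,\qquad \rho\subset D_0\subsetneq\dots\subsetneq D_s .
\end{equation}
Call this complex $\cC_{d+1}$. We construct successive controlled subdivisions $\cC_d,\dots,\cC_0$ into cylinders $\lambda+\wh\rho$, with $\rho$ a cell of $K$ or empty, such that $\cC_q$ has the following property.
\begin{itemize}
\item[$(P_q)$] If $\rho$ is inactive, $\dim\rho\geq q$, and the cell $\lambda+\wh\rho$ lies in $\wh D$ with $D$ active, then it is $V_D$-thin.
\end{itemize}

\emph{Step 2: from $\cC_{q+1}$ to $\cC_q$.} Let $\lambda+\wh\rho\subset\wh D$ be a cell of $\cC_{q+1}$, with $D$ active and $\rho$ inactive of dimension $q$. By Lemma~\ref{L:thin}(a) we may suppose that it is parallel to $V=V_D$. Put $V^+=V+\spn\wh\rho$ and $U=V^+\cap\dir\lambda$. Then $V^+=U\oplus\spn\wh\rho$, and $U\neq0$ because $\rho$ is inactive. Let $\kappa$ be the core of $\lambda$ for $U$. The cell $\kappa+\wh\rho$ is parallel to $V$. By Definition~\ref{D:marked}(b), every cell of $K$ whose cone contains it is active with the same subspace $V$. Thus all cells with recession cone $\wh\rho$ that contain $\kappa+\wh\rho$ have the same $U$ and the same $\kappa$.

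Suppose first that $\kappa+\wh\rho$ is a face of a cell $\kappa+\wh{\rho'}$ with $\rho'\supsetneq\rho$. Then $\rho'$ is inactive. Otherwise $V\subset\spn\wh{\rho'}$, and hence $U\subset\dir\kappa\cap\spn\wh{\rho'}=0$. So $\kappa+\wh\rho$ is thin by $(P_{q+1})$, and $\lambda+\wh\rho$ is thin by Lemma~\ref{L:thin}(b). We discard such pairs $(\kappa,\rho)$. For a remaining pair, every cell containing $\kappa+\wh\rho$ has the form $(\kappa*\mu)+\wh\rho$. In particular the open stars of the cells $\kappa+\wh\rho$ are disjoint.

In the barycentric coordinates of $\kappa$, the subspace $U$ belongs to a finite list depending only on the bounds. To see this, let $\phi_i$ be independent functionals as in Definition~\ref{D:marked}(a), and let $v$ be a vertex of $D$. The linear map $\Phi(x,h)=\big((\phi_i(x)-h\phi_i(v))_i,h\big)$ has kernel $V$, and it sends the vertices of $\kappa$ and $\rho$ to bounded points with bounded denominators. These points determine $U=\dir\kappa\cap\Phi^{-1}(\spn\Phi(\wh\rho))$.

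For each member of the list, fix a rational triangulation of $\kappa$ whose maximal simplices are split for $U$. To get one, triangulate the projection of $\kappa$ along $U$ so that the image of each face is a subcomplex, intersect the faces of $\kappa$ with the preimages of the simplices, and pull. The projection is then simplicial. Let $\tau$ be the core of a maximal simplex. It is the core of every simplex containing it, and it lies in no proper face of $\kappa$.

Cover each such $\tau$ by the blocks of Proposition~\ref{P:cyclic}, for the subspace $U$. Join each block with the link of $\tau$ in the triangulation of $\kappa$ and with the simplices $\mu$, and add $\wh\rho$. This gives a block for $V$ with $C=\wh\rho$, in which the new vertices contribute further polyhedra $F_k$ that are translates of $C$. The interiors of all these blocks are disjoint and open in $N$, and the blocks cover every cell $(\kappa*\mu)+\wh\rho$.

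Each face of these blocks is the sum of a face of $\wh\rho$ and a polytope $G$ in a bounded simplex of $\cC_{q+1}$. In barycentric coordinates $x_i$, the polytope $G$ belongs to a finite list depending only on the bounds. Cut every bounded simplex of $\cC_{q+1}$ along all hyperplanes $\sum c_ix_i=0$ with integers $|c_i|\leq M_0$. For a suitable bounded $M_0$, each $G$ is a union of cells. The cuts are compatible with faces. Triangulate by pulling, and subdivide each cylinder according to the triangulation of its simplex.

Now substitute all the blocks, and call the result $\cC_q$. It subdivides $\cC_{q+1}$. Substitution changes only cells whose recession cones are faces of the cones $\wh\rho$ with $\dim\rho=q$, so $(P_{q+1})$ persists. A cell of $\cC_q$ with $\rho$ inactive of dimension $q$ lies either in a cell already seen to be thin or in a block with $C=\wh\rho$. Hence $(P_q)$ holds.

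\emph{Step 3: slicing.} Let $M$ be a bounded common denominator of the vertices of $\cC_0$. Let $k$ be the least power of $n$ such that $k/M$ exceeds all their heights. Slice $\cC_0$ at height $k/M$ and rescale to height 1. This gives a subdivision of $K$. If $\lambda$ has vertices $(x_i,h_i)$ and $\rho\neq\emptyset$, then the slice of $\lambda+\wh\rho$ is
\[
E(\lambda,\rho)=\conv\bigcup_i(y_i+T_i\rho),\qquad y_i=\frac{Mx_i}{k},\quad T_i=1-\frac{Mh_i}{k}\in(0,1).
\]
Its vertices are controlled $R$-points, whatever denominators occurred in Step 2. The $y_i$ are affinely independent modulo $\dir\rho$, so $E(\lambda,\rho)$ is projectively the product of a simplex and $\rho$. A triangulation of $\rho$ therefore subdivides it into the polytopes $E(\lambda,\delta)$, for $\delta$ a simplex of the triangulation.

For active $\rho$, subdivide $E(\lambda,\rho)$ and its faces in this way, using the thin triangulation of the component of $\rho$. The pieces are thin by Lemma~\ref{L:thin}(b) with $U=\dir\rho$. These subdivisions do not conflict. Indeed, if a cell of $\cC_0$ has carrier \eqref{E:initial} in $\cC_{d+1}$, then every cell containing it has its recession cone in $\wh{D_0}$. Thus two cells with active recession cones can meet only if these cones belong to the same component.

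Triangulate the subdivided cells by pulling, and the others by coning. The cells $E(\lambda,\rho)$ with $\rho$ inactive are thin where required, by $(P_0)$. So the resulting triangulation is thin.
\end{proof}

\begin{cor}\label{C:cores}
A simplicial marked complex has a thin triangulation if its minimal active simplices have thin triangulations with common bounds.
\end{cor}
\begin{proof}
Each active simplex contains exactly one minimal active simplex, its core. The components are thus the stars of the cores. Join the triangulation of each core with its link, and apply Lemma~\ref{L:thin}(b) and Proposition~\ref{P:separation}.
\end{proof}

\subsection{General simplices}\label{S:simplices}

\begin{prop}\label{P:simplex}
Every simplicial marked complex has a thin triangulation.
\end{prop}
\begin{proof}
By Corollary~\ref{C:cores} it suffices to treat one active simplex $\sigma$, with subspace $V$. In its barycentric coordinates $V$ belongs to a finite list, and the choices below depend only on the member of that list and on $n$. In any subdivision of $\sigma$ we declare active the cells parallel to $V$.

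Let $V'\subset V$ be spanned by the edges of $\sigma$ whose directions lie in $V$. We use induction on $\dim V-\dim V'$. The case $V'=V$ is Corollary~\ref{C:split}.

Otherwise, collapsing these edges gives a simplicial map $t$, with kernel $V'$, from $\sigma$ onto a standard simplex $\Delta$. Choose a primitive integer vector $u\in t(V)$. It is not parallel to an edge of $\Delta$, by the definition of $V'$. Write $u=s(a-b)$, where $s$ is a positive integer and $a,b$ are relatively interior to disjoint faces $A,B$ of $\Delta$. Then $sa$ and $sb$ are integral. Write $\Delta=A*B*G$, with $G$ possibly empty.

Let $\pi$ be the projection along $u$, with origin $\pi(a)=\pi(b)$, and put $\beta=\pi(A*B)$. The complex $Z=\partial A*\partial B$ is nonempty and projects isomorphically onto $\partial\beta$. The upper boundary $A*\partial B$ and the lower boundary $\partial A*B$ each project bijectively onto $\beta$. As sets, they are the cones over $Z$ with apexes $a$ and $b$. The points $a$ and $b$ need not be $R$-points, so we keep the two boundaries apart by a flat wall.

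Choose an integer functional $\eta$ with $\eta(u)=1$, and $e\in R$ with $\eta(b)<e<\eta(a)$. Let $H=\{\eta=e\}$. Since $sR$ is dense in $\bbR$, there are arbitrarily small $\ve>0$ with $1-\ve\in sR$. For each vertex $v$ of $A*B$ put
\[
v^+=\ve v+(1-\ve)a,\qquad v^-=\ve v+(1-\ve)b,\qquad v^0=v^+-(\eta(v^+)-e)u\in H .
\]
These are $R$-points over $\ve\pi(v)$. Take $\ve$ so small that $v^0$ lies strictly between $v^+$ and $v^-$.

Triangulate the closure of $\beta\setminus\ve\beta$ by pulling the truncated cones over the simplices of $\pi(Z)$. Lift the outer vertices to $Z$, and the inner vertices to the points $v^+$, $v^0$ or $v^-$. This gives three piecewise linear sections, of which the first and last lie in the upper and lower boundary. Subdivide $A*B$ into the prisms between consecutive sections over these simplices, and the two polytopes into which $H$ cuts the part over $\ve\beta$. Join with $G$ and take preimages under $t$. The result is a subdivision $K=K_+\cup K_-$ of $\sigma$, where $K_+$ comes from the cells above the middle section and $H$, and $K_-$ from those below. Its vertices are $R$-points, since the vertices of the fiber of $t$ over an $R$-point are. No cell of $K_+\cap K_-$ is active. By Proposition~\ref{P:separation}, it suffices to find thin triangulations of $K_+$ and $K_-$ separately.

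Consider $K_+$; the other case is symmetric. The upper boundary over $\ve\beta$ is the image of $A*\partial B$ under a homothety centered at $a$, and has vertices $v^+$. Subdivide the upper polytope over $\ve\beta$ into the prisms between its simplices and $H$. After the corresponding subdivision of $K_+$, the map $\pi\circ t$ sends each cell onto a simplex, and vertices to vertices. Triangulate by pulling. Each maximal simplex is then split for the kernel of $\pi\circ t$, which is a subspace of $V$ of dimension $\dim V'+1$. The edges spanning this subspace lie in the core for $V$. The inductive hypothesis applies to these cores, and Corollary~\ref{C:cores} completes the proof.
\end{proof}

\subsection{Coprime dilations}

\begin{thm}\label{T:dilate}
For every $d$ and every $n\geq2d+2$ there is a power $c$ of $n$ such that $cK$ has a unimodular triangulation for every lattice simplicial complex $K$ in $\bbR^d$.
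\end{thm}
\begin{proof}
For a rational polytope $D$, let $V_w(D)\subset\dir D$ be the common kernel of the integer functionals of width at most $w$ on $D$. It can only shrink when $D$ shrinks or $w$ grows. We show by descending induction on $j$ that $K$ has a triangulation, whose vertices are controlled $R$-points, with $\dim V_w(D)\leq j$ for all simplices $D$ and a bounded $w$. For $j=d$ we take $K$ itself.

Suppose this holds for some $j\geq1$. Call $D$ active, with $V_D=V_w(D)$, if $\dim V_w(D)=j$ and the core $\kappa$ of $D$ for $V_w(D)$ also has $\dim V_w(\kappa)=j$. If a face $D'\subset D$ has $\dim V_w(D')=j$, then $V_w(D')=V_w(D)$ and the two simplices have the same core. Hence this is a marked complex.

Suppose that $\dim V_w(D)=j$ and $D$ is inactive. Then an integer functional of width at most $w$ on $\kappa$ is nonzero on $V_w(D)$. So $D$ is already $V_w(D)$-thin, by Lemma~\ref{L:thin}(b) with $U=\dir\kappa$. Take the thin triangulation of Proposition~\ref{P:simplex}. By Lemma~\ref{L:thin}(c), all its simplices have $\dim V_{w'}\leq j-1$ for a bounded $w'$.

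When $j=0$, clear denominators by a bounded power $n^e$. Each simplex then has $d$ independent integer functionals of bounded width. So $n^eK$ has a lattice triangulation with volumes at most some $v=v(d,n)$. Applying Proposition~\ref{P:volume} at most $v-1$ times with $a=n$, and using canonical triangulations for any remaining factor, we may take $c=n^{e+v}$.
\end{proof}

\section{Long edges}\label{S:long}

Let $P$ be a $d$-dimensional lattice polytope, which we may assume lies in $\bbR^d$. Long edges are used only through the following observation.

\begin{lem}\label{L:room}
Suppose that a lattice polytope $D$ of dimension $p$ contains $p$ lattice segments with independent directions and lattice lengths at least $L$. If $\eta L\geq dc$, then every translate of $\eta D$ in $\aff D$ contains a lattice point congruent modulo $c\bbZ^d$ to any given lattice point of $\aff D$.
\end{lem}
\begin{proof}
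We may suppose that $p\geq1$. Averaging the segments shows that $D$ contains a parallelepiped spanned by $(L/d)e_1,\dots,(L/d)e_p$, with $e_i$ independent lattice vectors. So $\eta D$ contains a fundamental domain for the lattice generated by the $ce_i$.
\end{proof}

\subsection{Reduction to simplices}
The diagonals of $P$ may be primitive, so a triangulation with long edges requires new vertices.

\begin{prop}\label{P:simplices}
For all $d$ and $L'$ there is an $L$ such that, if the edges of $P$ have lattice length at least $L$, then $P$ has a lattice triangulation whose edges have lattice length at least $L'$.
\end{prop}
\begin{proof}
Fix pairwise coprime integers $c_0,\dots,c_d\geq L'$, and put
\[
\theta=\frac1{d+3},\qquad t_l=\theta^{dl},\qquad\eta=\theta t_d,\qquad L=d\,c_0\cdots c_d/\eta .
\]
In each affine subspace $B$ spanned by vertices of $P$, choose a vertex $o(B)$. Say that a vertex $v$ has \emph{weight at least $t$} in $y$ if $y\in tv+(1-t)P$. Let $X_i$ be the set of lattice points $y\in P$ for which there are affinely independent vertices $w_0,\dots,w_i$, called \emph{witnesses}, such that for all $l\leq i$
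\begin{equation}\label{E:witness}
w_l\text{ has weight at least }\theta^it_l\text{ in }y,\qquad y\equiv o\big(\aff(w_0,\dots,w_l)\big)\pmod{c_l}.
\end{equation}
Then $X_0$ is the vertex set of $P$. Put $Y_i=X_i\cup\dots\cup X_d$.

Points of $X_m$, for $m\geq1$, can be produced as follows. Let $S$ be a set of vertices that is connected in the edge graph of $P$. Let $v\in S$, and let $w_0,\dots,w_m\in S$ be affinely independent. For $x\in\conv S$, the point
\begin{equation}\label{E:newpoint}
y=v+\sum_{l=0}^m\theta^mt_l(w_l-v)+\eta(x-v)
\end{equation}
is a convex combination, since $(d+2)\theta<1$, and it satisfies the conditions on weights. By the Chinese remainder theorem, the congruences \eqref{E:witness} have a solution in $\bbZ^d\cap\aff S$. The edges of $P$ between points of $S$ span $\dir S$, so Lemma~\ref{L:room} gives an $x$ with $y\in X_m$. In particular $X_d\neq\emptyset$.

We claim the following. If $i<d$ and $\xi$ is a functional with $\min_{Y_i}\xi<s:=\min_{Y_{i+1}}\xi$, then all $y\in Y_i$ with $\xi(y)\leq s$ are congruent modulo $c_i$.

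Add a constant so that $\min_P\xi=0$, and note that $s>0$. Let $S$ be the set of vertices with $\xi\leq s/t_{i+1}$. It is connected in the edge graph, since each vertex is joined to $P^\xi$ by a descending path. If $y\in Y_i$ and $\xi(y)\leq s$, then the witnesses $w_0,\dots,w_i$ of $y$ have weight at least $\theta^dt_i=t_{i+1}$, so they lie in $S$. If $\dim\aff S=i$, then they span $\aff S$, so $y\equiv o(\aff S)$ modulo $c_i$, as claimed.

Suppose instead that $\dim\aff S>i$. By hypothesis some point of $X_i$ has $\xi<s$, and its witnesses satisfy $\theta^it_l\,\xi(w_l)<s$. Choose $w_{i+1}\in S$ outside their affine hull, and a vertex $v$ with $\xi(v)=0$. Then \eqref{E:newpoint} gives $y\in X_{i+1}$ with
\[
\xi(y)\leq(i+1)\theta s+\theta^{i+1}s+\eta s/t_{i+1}\leq(d+2)\theta s<s .
\]
This contradicts the definition of $s$ and proves the claim.

Starting from the set $Y_0$, subdivide successively by the functions equal to $-1$ on $Y_{i+1}$ and $0$ elsewhere, for $i=0,\dots,d-1$. By \eqref{E:shell}, the vertices of each maximal cell lie either in $Y_d$ or in one of the sets considered in the claim. The points of $Y_d$ are congruent to $o(\bbR^d)$ modulo $c_d$. So each cell is $c_i$-divisible for some $i$, and pulling gives the required triangulation.
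\end{proof}

\subsection{Patching}
Apply Theorem~\ref{T:dilate} to $d+1$ distinct primes larger than $2d+2$. This gives pairwise coprime integers, from now on denoted $c_0,\dots,c_d$, each at least $d+2$, such that $c_iK$ has a unimodular triangulation for every lattice simplicial complex $K$ in $\bbR^d$. Any multiple of $c_i$ has the same property. Put
\[
\delta=\frac1{4(d+1)^2},\qquad\ve_q=\frac1{d+1}-3q\delta>0\qquad(0\leq q\leq d+1).
\]

\begin{defn}
A lattice simplicial complex $T$ in $\bbR^d$ has \emph{depth at most $q$} if there are functions $t_0,\dots,t_d:|T|\to[0,1]$ with sum 1 such that:
\begin{enumerate}
\item each $t_i$ varies by at most $\delta$ on each simplex;
\item at each point, at most $q$ of the $t_i$ are at least $\ve_q$;
\item a simplex on which $t_i\geq\ve_q$ everywhere is $c_i^{q+1}$-divisible.
\end{enumerate}
\end{defn}

\begin{lem}\label{L:depth}
There is an $L'=L'(d)$ such that every lattice simplicial complex $K$ in $\bbR^d$ with edges of lattice length at least $L'$ has a lattice triangulation of depth at most $d+1$.
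\end{lem}
\begin{proof}
Let $t_i$ be the function, affine on the simplices of the barycentric subdivision of $K$, that is 1 at the barycenters of the $i$-dimensional simplices and 0 at the other barycenters. If $t_i(x)>0$, then the carrier of $x$ in that subdivision contains the barycenter of a unique $i$-dimensional simplex $\rho_i(x)$. This is a face of the carrier $\sigma(x)$ of $x$ in $K$. Choose a vertex $o(\rho)$ of each simplex $\rho$ of $K$.

Take an iterated barycentric subdivision on whose simplices each $t_i$ varies by at most $\delta$. The number of iterations depends only on $d$. Hence there is an $\eta=\eta(d)\in(0,1)$ such that moving each vertex $x$ to any point $x'\in x+\eta(\sigma(x)-x)$ gives an isomorphic triangulation of $K$. Let $L'\geq d(c_0\cdots c_d)^{d+2}/\eta$. By the Chinese remainder theorem and Lemma~\ref{L:room}, we may take $x'$ to be a lattice point with
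\[
x'\equiv o(\rho_i(x))\pmod{c_i^{d+2}}\qquad\text{whenever }t_i(x)>0 .
\]
Transport the $t_i$ by the simplicial isomorphism. If $t_i>0$ at all vertices of a simplex, then these vertices have the same $\rho_i$, which gives (c). Condition (b) is vacuous.
\end{proof}

\begin{lem}\label{L:patch}
If $0\leq q\leq d+1$, every lattice simplicial complex $T$ of depth at most $q$ has a unimodular triangulation.
\end{lem}
\begin{proof}
We use induction on $q$. At each point some $t_i$ is at least $\ve_0$, so a complex of depth at most 0 is empty.

Let $q\geq1$. For $I\subset\{0,\dots,d\}$ with $|I|=q$, put $c_I=\prod_{i\in I}c_i$. Let $T_I$ be the full subcomplex on the vertices at which $t_i\geq\ve_q+\delta$ for all $i\in I$. On a simplex meeting $T_I$ we have $t_i\geq\ve_q$ for all $i\in I$. Such a simplex is $c_I^{q+1}$-divisible by (c), and it meets no other $T_{I'}$ by (b).

Each connected component of $T_I$ is thus a translate of $c_I^{q+1}X$ for a lattice simplicial complex $X$. A unimodular triangulation of $c_IX$ subdivides it into translates of $c_I^q\sigma$ with $\sigma$ unimodular. The new vertices are congruent to the old ones modulo $c_I^q$. Do this for all components of all $T_I$, and extend by joins to a triangulation $T'$ of $T$. The simplices of $T'$ lying in a simplex that meets $T_I$ are $c_I^q$-divisible, and the other simplices of $T$ are unchanged.

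Let $\Omega$ be the set of vertices of $T'$ at which $q$ of the $t_i$ are at least $\ve_q+2\delta$. Let $T''$ consist of the simplices of $T'$ with no vertex in $\Omega$. By (a), a simplex with a vertex in $\Omega$ lies in some $T_I$. Since $c_I^q\geq d+2$, Corollary~\ref{C:excision} extends any unimodular triangulation of $T''$ to $T'$.

It remains to check that $T''$ has depth at most $q-1$, with the same functions $t_i$. Condition (a) is inherited. If $q$ of the $t_i$ were at least $\ve_{q-1}=\ve_q+3\delta$ at a point of $T''$, then the vertices of its carrier would lie in $\Omega$. This proves (b). Finally, suppose that $t_i\geq\ve_{q-1}$ on a simplex of $T''$. Then $t_i\geq\ve_q$ on its carrier in $T$. If that carrier meets no $T_I$, it is unchanged and $c_i^{q+1}$-divisible. If it meets $T_I$, then $i\in I$ by (b) for $T$. In both cases the simplex is $c_i^q$-divisible, which is (c).
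\end{proof}

\begin{thm}\label{T:main}
For every $d$ there is an integer $\ell_d$ such that every $d$-dimensional lattice polytope whose edges all have lattice length at least $\ell_d$ has a unimodular triangulation.
\end{thm}
\begin{proof}
Take $L'$ from Lemma~\ref{L:depth}, and let $\ell_d$ be the corresponding $L$ of Proposition~\ref{P:simplices}. The polytope then has a lattice triangulation of depth at most $d+1$, and Lemma~\ref{L:patch} applies.
\end{proof}

\appendix
\section{Simplices of bounded volume}\label{S:volume}

We follow the box point method of \cite{KKMS,HPPS,Liu}. Lemma~\ref{L:product} accepts any admissible triangulation on the outside of a collar, and this lets us treat all simplices at once.

\begin{prop}\label{P:volume}
Let $K$ be a lattice simplicial complex in $\bbR^d$ with volumes at most $v$, where $v\geq2$. For every integer $a\geq2d$, the complex $aK$ has a lattice triangulation with volumes at most $v-1$.
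\end{prop}
\begin{proof}
A \emph{box point} of a lattice simplex with vertices $v_i$ is a nonzero tuple $(b_i)$ with $0\leq b_i<1$, such that $h=\sum b_i$ is an integer and $b=\sum b_iv_i$ is a lattice point. Then $1\leq h\leq d$. A simplex has a box point exactly when it is not unimodular, and the box points of a face are those supported on it. Order the vertices of $K$, and also the finite set of all box points of its simplices.

By induction on dimension we construct compatible admissible triangulations of the $a\sigma$, with volumes less than $\vol\sigma$ when $\sigma$ is not unimodular. If $\sigma$ is unimodular, use the canonical triangulation. Otherwise let $(b_i)$ be its first box point, and let $F$ be the face on which it is supported. Denote the first vertex of $F$ by $v_0$, and the facet of $\sigma$ opposite $v_i$ by $G_i$.

We first triangulate $(a-h)\sigma$, noting that $a-h\geq h$. Cut it along the hyperplanes $x_0=1,\dots,a-2h$. The piece at $v_0$ is a translate of $h\sigma$. Triangulate it by coning from $b$ over the canonical triangulations of the facets $hG_i$ with $b_i>0$. The maximal simplices have volumes $b_i\vol\sigma$.

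Each other piece is a translate of a slab $\conv(E_0\cup E_1)$, where
\[
E_0=mG_0,\qquad E_1=v_0+(m-1)G_0,\qquad m>h .
\]
It contains $E_2=b+(m-h)G_0$. Subdivide the slab as in \eqref{E:shell}, with $Y'$ the vertex set of $E_2$. The direction of $E_2^\xi$ lies in that of the corresponding face of the slab, so the maximal cells correspond to the facets of the slab disjoint from $E_2$. They are $\conv(E_0\cup E_2)$, $\conv(E_1\cup E_2)$, and, if $\dim\sigma\geq2$, the convex hulls of the three copies of $G_0\cap G_i$, for $i\neq0$ with $b_i>0$. For these cells $\nu/\vol\sigma$ equals $b_0$, $1-b_0$ and $b_i$ respectively, all less than 1. Apply Lemma~\ref{L:product} with the canonical triangulations of $E_0,E_1,E_2$.

This triangulates $(a-h)\sigma$ with volumes less than $\vol\sigma$. On a face containing $F$ it restricts to the same construction for that face. On any other face $G$ it consists of canonical triangulations and of slabs with $\nu=\vol G$. So it is admissible.

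Use this triangulation on $\sigma'=b+(a-h)\sigma$. Fill the collar cells \eqref{E:collar} by Lemma~\ref{L:product}, using the triangulations already constructed on the $aG_i$ with $b_i>0$. The volumes are at most $b_i\vol\sigma<\vol\sigma$. A face of $\sigma$ not containing $F$ lies in one of these $G_i$. A face containing $F$ has the same first box point and the same $v_0$. In either case it receives the triangulation already assigned to it.
\end{proof}

\end{document}
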